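\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\negl}{\mathrm{negl}}
\renewcommand{\bar}{\overline}

\begin{document}
\title[Higher order correlations in function fields]{Higher order correlations of multiplicative functions in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Elliott's conjecture over $\Fq[t]$ for every fixed prime power $q$, for correlations of every order, and without logarithmic averaging. That is, if $f_1,\dots,f_k$ are $1$-bounded multiplicative functions, one of which is non-pretentious, then
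\[
\sum_{\substack{\deg G=N\\ G\text{ monic}}}f_1(A_1G+B_1)\cdots f_k(A_kG+B_k)=o(q^N)
\]
for pairwise non-proportional forms. Klurman, Mangerel and Ter\"av\"ainen had obtained the logarithmically averaged case $k=2$. We deduce that non-pretentious functions are Gowers uniform of all orders in almost all intervals of any growing length.

The proof replaces the entropy decrement argument by an argument that works in a single degree. It also classifies, in every characteristic, the local polynomial structures that are compatible with dilation by primes.
\end{abstract}
\maketitle

\section{Introduction and Results}

Over the integers, Elliott's conjecture (as corrected in~\cite{mrt}) predicts that the correlations
\[
\frac1x\sum_{n\le x}f_1(n+h_1)\cdots f_k(n+h_k)
\]
of bounded multiplicative functions tend to zero unless every $f_i$ pretends to be a twisted Dirichlet character. Starting from the Matom\"aki--Radziwi\l\l{} theorem~\cite{mr}, Tao~\cite{tao} proved the case $k=2$ with logarithmic weights. With the same weights, Tao and Ter\"av\"ainen~\cite{tt} treated the Liouville function for odd $k$. For $k=2$ the weights were recently removed in~\cite{openai}; see also~\cite{hr,lichtman} for quantitative results.

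Klurman, Mangerel and Ter\"av\"ainen~\cite{kmt} established the theorems of Matom\"aki--Radziwi\l\l{} and of Tao over $\Fq[t]$, with $q$ fixed. Their correlation theorem~\cite[Theorem 1.4]{kmt} has the same two restrictions as Tao's: there are two factors, and the average is logarithmic. In this paper we remove both.

Write $\mc M$ and $\mc P$ for the monic and the monic irreducible polynomials in $\Fq[t]$, with a subscript to specify the degree. Put $|G|=q^{\deg G}$ and $\mb U=\{z\in\mb C:|z|\le1\}$. The pretentious distance is given by
\[
\mb D(f,g;N)^2=\sum_{P\in\mc P_{\le N}}\frac{1-\operatorname{Re}f(P)\bar{g(P)}}{|P|}.
\]
The known obstructions to cancellation are built from Dirichlet characters, the functions $e_\theta(G)=e^{2\pi i\theta\deg G}$, and short interval characters. A short interval character of length at most $m$ is a unimodular completely multiplicative function that depends only on the $m$ coefficients after the leading one.

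\begin{defn}\label{def:np}
A multiplicative function $f\colon\mc M\to\mb U$ is \emph{non-pretentious} if for every fixed $W$ we have
\[
\min_{\psi,\xi,\theta}\mb D(f,\psi\xi e_\theta;N)\to\infty\qquad(N\to\infty),
\]
where $\psi$ runs over Dirichlet characters with modulus of degree at most $W$, $\xi$ over short interval characters of length at most $N$, and $\theta$ over $[0,1]$.
\end{defn}

This is exactly the hypothesis of~\cite[Theorem 1.4]{kmt}.

\begin{thm}[Elliott's conjecture in function fields]\label{thm:main}
Let $q$ be any prime power and let $k\ge1$. Fix $A_1,\dots,A_k\in\mc M$ and $B_1,\dots,B_k\in\Fq[t]$ with $A_iB_j\ne A_jB_i$ for $i\neq j$. Let $f_1,\dots,f_k\colon\mc M\to\mb U$ be multiplicative, with $f_1$ non-pretentious. Then, as $N\to\infty$,
\[
\frac1{q^N}\sum_{G\in\mc M_N}f_1(A_1G+B_1)\cdots f_k(A_kG+B_k)=o(1).
\]
\end{thm}

The M\"obius function is non-pretentious, so Chowla's conjecture over $\Fq[t]$ is a special case. Another consequence is a higher order form of the Matom\"aki--Radziwi\l\l{} theorem. The norm below is the Gowers $U^k$ norm averaged over the intervals of $q^H$ elements in $\mc M_N$; see Section~\ref{sec:notation}.

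\begin{thm}[Gowers uniformity in almost all short intervals]\label{thm:gowers}
Let $f\colon\mc M\to\mb U$ be multiplicative and non-pretentious, and let $k\ge1$. If $H=H(N)\le N$ tends to infinity, then $\|f\|_{U^k(N,H)}=o(1)$.
\end{thm}

\textbf{Remarks.}
\begin{itemize}
\item Taking $k=2$ in Theorem~\ref{thm:main} and averaging over $N$ recovers~\cite[Theorem 1.4]{kmt}. As there, for real $f$ and odd $q$ it is enough to test $\xi=1$ and $\theta\in\{0,1/2\}$ in Definition~\ref{def:np}. Indeed, a bounded distance forces $(\psi\xi)^2$ to be principal and $\|2\theta\|\ll1/N$, and $\xi$ has odd order.

\item For the M\"obius function, Sawin and Shusterman~\cite{ss} proved the $k$-point conjecture, with a power saving, in odd characteristic $p$ when $q>p^2k^2e^2$. The limit $q\to\infty$ was treated in~\cite{cr,carmon}. These arguments express $\mu$ through discriminants, which is not possible for a general multiplicative function.

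\item Theorem~\ref{thm:gowers} gives cancellation against polynomial phases that may vary with the interval. In~\cite[Theorem 7.1]{kmt} the phase is linear and is the same on all intervals. For the M\"obius function on full intervals see~\cite{bl,meilin,milicevic}, and for short intervals of integers see~\cite{mrttz,pilatte,walsh1,walsh2}.

\item The proof uses compactness, and we obtain no rate of decay.
\end{itemize}

\subsection{Proof ideas}
As in~\cite{tao}, we multiply the pattern $G+B_i$ by a prime $Q$ of degree $u$ and try to discard the resulting condition $Q\mid G$. Once it is gone, the correlation is controlled by a Gowers norm on intervals of $q^u$ elements. The entropy decrement argument discards the condition only for $u\ll\log N$, and only on average over $N$. We discard it for each $N$ and with $u/\log N\to\infty$. We also prove Gowers uniformity in that range.

For the first task we begin by multiplying the pattern by a product $D$ of many small primes. Auxiliary primes of this kind appear in the work on two-point correlations in~\cite{openai,lichtman}, where they are combined with the trace method. We use them differently. We reveal the values of the $f_i$ at the multiples of a sparse family of $D$, and show by a martingale argument that the correlation survives when each $f_i$ is replaced by its conditional expectation. One step resembles the pinning lemma of~\cite{montanari}. The new functions carry only $N^{o(1)}$ bits per interval, so they are almost independent of $G\bmod Q$.

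For the second task we follow Walsh~\cite{walsh1,walsh2} in lifting local structure to longer and longer intervals, with the Riemann hypothesis supplying expansion. A new difficulty is that a correlating polynomial phase is determined only up to a term of bounded rank, and such errors accumulate under lifting. We therefore replace phases by canonical finite partitions, which match exactly. These can be glued as in low degree testing~\cite{rs}. The Frobenius map then shows that they come from characters.

\subsection{Structure of the Paper}
Sections~\ref{sec:p1} and~\ref{sec:p2} contain preliminaries on characters, polynomials and averages over primes. In Section~\ref{sec:unif} we prove Gowers uniformity when $H/\log N\to\infty$. Section~\ref{sec:ent} reduces correlations to functions of small entropy. Theorems~\ref{thm:main} and~\ref{thm:gowers} are proved in Section~\ref{sec:ell}.

\section{Notation}\label{sec:notation}

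We write $p$ for the characteristic, $e(x)=e^{2\pi ix}$, and $\E$ for an average. Implied constants may depend on $q$, on the orders $k$ and $s$, and on the fixed linear forms. We put $m_D(G)=|D|1_{D\mid G}$.

Let $V_H=\{h:\deg h<H\}$. An \emph{interval of dimension $H$} is a coset of $V_H$ in some $\mc M_N$. Put $T=1/t$ and $U_m=(1+T\Fq[T])/(T^{m+1})$. The map $G\mapsto t^{-\deg G}G$ is a homomorphism from monic rational functions to $U_m$, and its fibres in $\mc M_N$ are the intervals of dimension $N-m$. A \emph{Hayes character} is a character of a group $(\Fq[t]/M)^\times\times U_m$. It is the product of a Dirichlet character and a short interval character.

With $\mc C$ denoting complex conjugation, we set
\[
\|g\|_{U^k(N,H)}^{2^k}=\E_{G\in\mc M_N}\E_{h\in V_H^k}\prod_{\omega\in\{0,1\}^k}\mc C^{|\omega|}g(G+\omega\cdot h).
\]
By the Cauchy--Schwarz inequality this is non-increasing in $H$. The norm $\|g\|_{U^k}$ on a finite affine space over $\mb F_p$ is defined in the same way. A \emph{cube} is a family $(x+\omega\cdot h)_\omega$.

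A map from an affine space over $\mb F_p$ to an abelian group is a \emph{polynomial of degree $\le s$} if it is killed by any $s+1$ difference operators $\Delta_h$. A \emph{phase} of degree $\le s$ is a function $e(\phi)$ with $\phi$ such a polynomial into $\mb R/\mb Z$. A \emph{local phase} of degree $\le s$ is a function that on each interval is a phase of degree $\le s$ times a constant in $\mb U$. Affine subspaces $W_1,\dots,W_r$ of $V$ are \emph{independent} if $V\to\prod_iV/W_i$ is onto. In an interval of dimension $H$, the sets of multiples of $r$ distinct primes of degree $u$ are independent if $ru\le H$.

\section{Preliminaries I: Hayes Characters and Polynomials}\label{sec:p1}

\subsection{Quoted results}

\begin{lem}[Riemann hypothesis; see~\cite{rhin} and {\cite[Lemma 3.1]{kmt}}]\label{lem:weil}
If $\chi$ is a non-trivial character of $(\Fq[t]/M)^\times\times U_m$, then $\E_{Q\in\mc P_u}\chi(Q)\ll(\deg M+m)q^{-u/2}$.
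\end{lem}

\begin{lem}[Hal\'asz's theorem; see~\cite{ghs} and {\cite[Theorem 3.5]{kmt}}]\label{lem:halasz}
If $f\colon\mc M\to\mb U$ is multiplicative and $M=\min_\theta\mb D(f,e_\theta;N)^2$, then $\E_{G\in\mc M_N}f(G)\ll(1+M)e^{-M}$.
\end{lem}

\begin{lem}[Tao--Ziegler {\cite[Theorems 1.11, 1.20 and Lemma 1.7]{tz}}]\label{lem:tz}
Let $s\ge1$ and $\delta>0$. The following hold on any finite affine space over $\mb F_p$.
\begin{enumerate}
\item[(i)] If $|g|\le1$ and $\|g\|_{U^{s+1}}\ge\delta$, then $|\la g,e(\phi)\ra|\gg_\delta1$ for some phase of degree $\le s$.
\item[(ii)] A phase of degree $\le s$ with $U^s$ norm at least $\delta$ is a linear combination of $O_\delta(1)$ phases of degree $\le s-1$, with coefficients in $\mb U$.
\item[(iii)] If $\phi$ is an $\mb R/\mb Z$-valued polynomial of degree $\le s$, then $p\phi$ has degree $\le s-1$.
\end{enumerate}
\end{lem}

By (iii), $\phi$ takes values in a coset of $p^{-s}\mb Z/\mb Z$. Part (ii) is the statement that $\phi$ has bounded rank, followed by a Fourier expansion.

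\subsection{Restricting and gluing polynomials}

\begin{lem}[Restriction]\label{lem:restr}
Let $(W_i)_{i\in J}$ be affine subspaces of $V$, any $2^{s+1}$ of which are independent. For every phase of degree $\le s$,
\[
\E_{i\in J}|\E_{W_i}e(\phi)-\E_Ve(\phi)|\ll|J|^{-1/2^{s+1}}.
\]
\end{lem}

\begin{proof}
Let $m_i=\frac{|V|}{|W_i|}1_{W_i}$ and $g_i=c_i(m_i-1)e(\phi)$ with $|c_i|=1$. Let $\Gamma_j$ be the average of
\[
\E_{x\in V}\prod_{\omega\in\{0,1\}^j}\mc C^{|\omega|}g_{i_\omega}(x+\omega\cdot h)
\]
over $h$ and over distinct indices $i_\omega$. By independence the displayed quantity is $O(1)$. Cauchy--Schwarz in $h$ therefore gives $|\Gamma_j|^2\le|\Gamma_{j+1}|+O(1/|J|)$ for $j\le s$, the error coming from repeated indices. In $\Gamma_{s+1}$ the phase disappears, so $\Gamma_{s+1}=0$ by independence. For suitable $c_i$, the quantity to be bounded is $\Gamma_0$.
\end{proof}

\begin{lem}[Gluing]\label{lem:glue}
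Let $W_0,\dots,W_r$ be independent affine subspaces of $V$, and let $E_i\colon W_i\to\mb F_p$ be polynomials of degree $\le r$ that agree on pairwise intersections. They have a unique common extension to $V$ of degree $\le r$.
\end{lem}

\begin{proof}
Choose coordinates $V=V'\times\prod_i V/W_i$ with $W_i=\{x_i=0\}$, and let $\pi_S$ set the coordinates in $S$ to zero. Any $E$ of degree $\le r$ satisfies $E=\sum_{S\ne\emptyset}(-1)^{|S|-1}E\circ\pi_S$, which gives uniqueness. Use this formula to define $E$ from the $E_i$. On $W_i$ the terms $S$ and $S\cup\{i\}$ cancel for non-empty $S\not\ni i$, leaving $E_i$.
\end{proof}

The next lemma turns multiplicative invariance into additive invariance.

\begin{lem}[Inversion]\label{lem:inv}
Let $\mc O$ be a commutative $\mb F_p$-algebra, let $X$ be a coset of a submodule $\mc I$ of an $\mc O$-module, and let $E\colon X\to\mb F_p$ have degree $\le r$. Let $(\rho_\omega)_{\omega\in\{0,1\}^r}$ be a cube of units of $\mc O$, each preserving $X$ and $E$. Then $E$ is invariant under translation by $a^r\mc I$, where $a=\sum_\omega(-1)^{|\omega|}\rho_\omega^{-1}$.
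\end{lem}

\begin{proof}
We show by downward induction on $i$ that $\Delta_{h_1}\cdots\Delta_{h_i}E=0$ for $h_1\in a^{r+1-i}\mc I$ and $h_2,\dots,h_i\in\mc I$. This holds for $i=r+1$. If it holds for $i+1$, then for $h_1\in a^{r-i}\mc I$ the $i$-fold difference is a constant $\beta(h_1,\dots,h_i)$, additive in each variable. Invariance gives
\[
\beta(\rho_\omega^{-1}h_1,h_2,\dots,h_i)=\beta(h_1,\rho_\omega h_2,\dots,\rho_\omega h_i).
\]
The right side has degree at most $i-1<r$ in $\omega$. Summing with the signs $(-1)^{|\omega|}$ yields $\beta(ah_1,h_2,\dots,h_i)=0$.
\end{proof}

\section{Preliminaries II: Averages over Primes}\label{sec:p2}

\subsection{A generalized von Neumann inequality}

\begin{lem}\label{lem:vn}
Let $k\ge2$, let $B_1,\dots,B_k\in V_b$ be distinct, and let $g_i\colon\mc M_n\to\mb U$. For some $c>0$ and all integers $w\ge2$ with $w^2+b\le u\le n-b$,
\[
\E_{Q\in\mc P_u}\Big|\E_{G\in\mc M_n}\prod_ig_i(G+QB_i)\Big|^2\ll w^2\min_i\|g_i\|_{U^k(n,u)}+e^{-cw}.
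\]
\end{lem}

\begin{proof}
Put $a(h)=\E_G\prod_ig_i(G+hB_i)$ for $h\in\mc M_u$. For every $\varrho\colon\mc M_u\to\mb C$ we claim that
\begin{equation}\label{eq:cs}
\big|\E_h\varrho(h)|a(h)|^2\big|\le\|\varrho\|_{U^k},\qquad \E_h|a(h)|\ll\|g_1\|_{U^k(n,u)}.
\end{equation}
For the first bound, expand the square. Shift $h$ by $\sum_jx_j$ and both copies of $G$ by $-\sum_jB_jx_j$, with $x_j\in V_u$. The factors $g_i$ do not depend on $x_i$, and $k$ applications of Cauchy--Schwarz remove them.

For the second bound, write $|a(h)|$ as $a(h)$ times a unimodular function of $h$. Shift $h$ by $\sum_{j\ge2}x_j$ and $G$ by $x_1-\sum_{j\ge2}B_jx_j$, with $x_j\in V_{u-b}$. The same argument gives the box norm of $g_1$ along $V_{u-b}$ and the groups $(B_1-B_j)V_{u-b}$. These have bounded index in $V_u$. Detect them by additive characters, absorb the characters into the copies of $g_1$, and apply the Gowers--Cauchy--Schwarz inequality. This proves~\eqref{eq:cs}.

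Let $\varrho_z(h)=\prod_{\deg P\le z}(1-|P|^{-1})^{-1}1_{P\nmid h}$ and $z=\lfloor u/w\rfloor$. A random cube in $\mc M_u$ is exactly equidistributed to every modulus of degree $\le u$, and its vertices are pairwise independent modulo each such prime. Expand $\|\varrho_z-\varrho_w\|_{U^k}^{2^k}$ and apply the fundamental lemma of the sieve~\cite[Chapter 6]{fi} to each term. The result is a product of local factors $1+O(|P|^{-2})$, times $1+O(e^{-w})$. The factors with $\deg P\le w$ are the same for all terms. The main terms therefore cancel, and $\|\varrho_z-\varrho_w\|_{U^k}\ll e^{-2cw}$ for some $c>0$. Since $\E_Q|a(Q)|^2\ll w\,\E_h\varrho_z(h)|a(h)|^2$ and $\varrho_w\ll w$, the lemma follows from~\eqref{eq:cs} and symmetry in $i$.
\end{proof}

\subsection{Projections and dilations}\label{sec:limit}
We shall pass to limits along a non-principal ultrafilter on the values of $N$ under consideration. A sequence of finite objects is called \emph{internal}. An internal probability space carries its Loeb measure, for which Fubini's theorem holds. Bounded measurable functions agree almost everywhere with limits of bounded internal ones. Functions may depend on auxiliary random parameters, which are then averaged over in all norms and inner products.

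Let $y_0<y_1<y_2\le(\log N)^2$, where $y_0/\log N$, $y_1/y_0$ and $y_2/y_1$ all tend to infinity. Let $u\in[y_0,y_1]$ and $u'\in[y_1,y_2]$ be independent random integers, with probabilities proportional to $1/u$ and $1/u'$. Call a prime \emph{large} if its degree is at least $y_0$.

Let $n\sim N$. By \emph{level $\sigma$}, for $|\sigma|\le2y_2$, we mean $\mc M_{n+\sigma}$ with a probability density $\nu$. We assume that $\nu$ is periodic modulo a polynomial of degree $N^{o(1)}$ without large prime factors, and that $\nu(QG)=\nu(G)$ for large $Q$. Let $g\colon\mc M\to\mb U$ satisfy $g(QG)=\gamma(Q)g(G)$ with $|\gamma(Q)|=1$ for large $Q$. Put
\[
S_Qv(G)=\bar{\gamma(Q)}v(QG),\qquad S_u=\E_{Q\in\mc P_u}S_Q,
\]
so that $S_Qg=g$.

Suppose that at each level we are given a class of bounded internal functions, with closed span $\mc H_\sigma$ in $L^2(\nu)$. Suppose that the $S_Q$ preserve these classes, and that their members satisfy
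\begin{equation}\label{eq:iso}
\E_{Q\in\mc P_y}\la S_Qv,S_Qv'\ra=\la v,v'\ra\qquad(y_0\le y\le y_2).
\end{equation}
If parameters are present, membership in a class is required uniformly in them. An average of members over a parameter lies in $\mc H_\sigma$, since it is approximated in $L^2$ by a bounded number of random samples. Hence $S_u\colon\mc H_\sigma\to\mc H_{\sigma-u}$ is a contraction, and introducing an unused parameter does not alter projections onto $\mc H_\sigma$. Let $S_u^*$ be the adjoint, and let $F_\sigma$ be the projection of $g$ onto $\mc H_\sigma$.

\begin{lem}\label{lem:proj}
\textup{(i)} For $\sigma\in\{0,u\}$ we have $F_\sigma=\E_{u'}S_{u'}^*F_{\sigma-u'}$.

\textup{(ii)} For almost all $u,u'$ and $Q\in\mc P_u$ we have $S_QF_{u-u'}=F_{-u'}$. Consequently $S_uF_{u-u'}=F_{-u'}$ and $S_u^*F_{-u'}=F_{u-u'}$.
\end{lem}

\begin{proof}
The functions $m_Q-1$ are orthogonal in $L^2(\nu)$, with squared norms at most $|Q|$. So $\E_{u'}\E_{Q\in\mc P_{u'}}m_Q=1$ in the limit. If $v\in\mc H_\sigma$ does not depend on $u'$, then
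\[
\la S_{u'}v,F_{\sigma-u'}\ra=\la S_{u'}v,g\ra=\E_{u'}\E_Q\la m_Qv,g\ra=\la v,F_\sigma\ra.
\]
This is (i). The same computation with $u$ in place of $u'$ gives
\[
\la S_uF_{-u'},F_{-u'-u}\ra=\|F_{-u'}\|^2.
\]
The laws of $(u,u')$ and $(u,u'+u)$ differ by $o(1)$ in total variation, so $\|F_{-u'-u}\|=\|F_{-u'}\|$. By~\eqref{eq:iso} we get $S_QF_{-u'}=F_{-u'-u}$ almost surely. Changing variables once more gives (ii).
\end{proof}

\section{Gowers Uniformity of Non-Pretentious Functions}\label{sec:unif}

In this section we prove the following case of Theorem~\ref{thm:gowers}.

\begin{prop}\label{prop:unif}
Let $f$ be completely multiplicative, unimodular and non-pretentious, and let $s\ge1$. If $H\le N$ and $H/\log N\to\infty$, then $\|f\|_{U^{s+1}(N,H)}=o(1)$.
\end{prop}

Suppose that this fails along a sequence of $N$. By monotonicity we may assume that $H\le(\log N)^2$. Put $m=N-H$ and $U=U_m$. In this section an interval in any degree is a fibre of the map to $U$.

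\subsection{Canonical partitions}
Let $V$ be an internal affine space over $\mb F_p$. Let $\mc A_j$ be the closure in $L^\infty(V)$ of the span of the phases of degree $\le j$. It is a $C^*$-algebra, and $\mc A_0=\mb C$.

An idempotent of $\mc A_s$ is a function of finitely many phases. It is therefore the indicator of a \emph{polynomial set}, meaning an internal set whose indicator is an $\mb F_p$-valued polynomial of bounded degree. Here we use that every map $\mb Z/p^s\mb Z\to\mb F_p$ is a polynomial, and that polynomial maps compose. Polynomial sets that agree almost everywhere are equal, since a non-zero polynomial of bounded degree is non-zero on a positive proportion of $V$.

For $j\ge1$, call two phases of degree $\le j$ \emph{equivalent} if their ratio has non-zero $U^j$ norm. By Lemma~\ref{lem:tz}(ii), this happens exactly when the ratio lies in $\mc A_{j-1}$. Inequivalent phases are orthogonal, and the classes form a group of exponent $p$. The \emph{components} of order $j$ of $a\in\mc A_j$ are its orthogonal projections onto the closed spans of the classes. The projection onto the span of a subgroup of classes is a conditional expectation. So this projection, and the one belonging to any coset, is a contraction on $L^\infty$. Approximating by finite sums of phases, we see that:
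\begin{itemize}
\item $a$ is a uniform limit of finite sums of its components;
\item each component $b$ lies in some $e(\phi)\mc A_{j-1}$, so that $b^p\in\mc A_{j-1}$;
\item the components of the elements of a precompact subset of $\mc A_j$ form a precompact set.
\end{itemize}

Given $w\in\mc A_s$, put $\mc T_0=\mb Uw\cup\mb U$. Obtain $\mc T_{l+1}$ from $\mc T_l$ by adjoining all sums and products of two elements, all conjugates, and all components of the orders $j\le s$ for which they are defined. Let $\mc A$ be the uniform closure of $\bigcup_l\mc T_l$. Let $\mc B^{l}(w)$ be the partition generated by the idempotents of $\mc A$ within distance $1/3$ of $\mc T_l$.

\begin{lem}\label{lem:canon}
\textup{(i)} An internal average of phases of degree $\le j$, with coefficients in $\mb U$, lies in $\mc A_j$.

\textup{(ii)} The $\mc B^l(w)$ are increasing finite partitions into polynomial sets, and $w$ is measurable with respect to their join.
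\end{lem}

\begin{proof}
(i) We use induction on $j$. Only countably many classes occupy a positive proportion of the average. Exhaust them by disjoint internal sets of indices, on each of which the ratio to a fixed phase has $U^j$ norm bounded below. By Lemma~\ref{lem:tz}(ii) and induction, each such set contributes an element of $\mc A_j$, and these contributions are absolutely summable in $L^\infty$. What remains has $L^2$ norm zero, since almost all pairs of remaining phases are orthogonal.

(ii) Each $\mc T_l$ is precompact and distinct idempotents are at distance $1$, so $\mc B^l(w)$ is finite. Let $\mc A'$ be the closed span of the idempotents of $\mc A$. We show by induction on $j$ that $\mc A_j\cap\bigcup_l\mc T_l\subset\mc A'$. It is enough to treat a component $b$, and then $b^p\in\mc A'$. Take a partition by idempotents of $\mc A$ on whose cells $b^p$ is nearly constant. On each cell, $b$ is either uniformly small or uniformly close to $p$ separated values. In the second case the functional calculus splits the cell within $\mc A$. Hence $b\in\mc A'$.
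\end{proof}

A partition of $\mc M_n$ has \emph{complexity $\le r$} if it splits each interval $I$ into at most $r$ cells, every cell lies in an interval, and the function $E\colon I^2\to\mb F_p$ indicating a common cell has degree $\le r$. Partitions of $\mc M_n$ and $\mc M_{n+u}$ \emph{match at} $(x,Q)\in U\times\mc P_u$ if the map $G\mapsto QG$ pulls the partition of the interval $x$ back to that of the interval $x/Q$.

\begin{lem}\label{lem:match}
There is $\delta>0$ with the following property. For each $\e>0$ there is $r$ such that, along a sequence of $N$, we can find integers $u,n$ and partitions $\mc B_0,\mc B_1$ of $\mc M_n,\mc M_{n+u}$ of complexity $\le r$ for which:
\begin{enumerate}
\item[(i)] $u/\log N\to\infty$, $u=o(H)$ and $n=N-o(H)$;
\item[(ii)] $\|\E(f\mid\mc B_0)\|_1\ge\delta$;
\item[(iii)] $\mc B_0$ and $\mc B_1$ match at all but a proportion $\e$ of the pairs $(x,Q)$.
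\end{enumerate}
\end{lem}

\begin{proof}
Apply Subsection~\ref{sec:limit} with level zero equal to $\mc M_N$, with $\nu=1$, $g=f$ and $y_2=o(H)$, and with the class of local phases of degree $\le s$. Lemma~\ref{lem:restr} gives~\eqref{eq:iso}, and $F_0\ne0$ by Lemma~\ref{lem:tz}(i). Put $F=F_{u-u'}$ and $F'=F_{-u'}$. By Lemma~\ref{lem:proj}, $F'\ne0$ and $S_QF=F'$ almost surely. Both functions are conditional expectations of $f$, so they are $L^2$ limits of $1$-bounded finite sums of local phases.

On each interval define the dual function
\[
\mathsf Dv(x)=\E_h\prod_{\omega\in\{0,1\}^{s+1}\setminus\{0\}}\mc C^{|\omega|+1}v(x+\omega\cdot h).
\]
On $1$-bounded functions, $\mathsf D$ is continuous from $L^2$ to $L^\infty$, and it commutes with unimodular scalars. By Lemma~\ref{lem:canon}(i), $w=\mathsf DF$ and $w'=\mathsf DF'$ lie in $\mc A_s$ on almost every interval. On an interval where $F'\neq0$ we have $\la f,w'\ra=\|F'\|_{U^{s+1}}^{2^{s+1}}>0$. By Lemma~\ref{lem:canon}(ii) we can fix $l$ so that $\E(f\mid\mc B^l(w'))$, formed interval by interval, is not almost everywhere zero.

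Choose a countable group $\Phi$ of unimodular local phases such that, on almost every interval, the following hold. The function $F$ lies in the $L^2$ closure of the span of $\Phi$. The function $w$ lies in its uniform closure. The expansions of Lemma~\ref{lem:tz}(ii) for members of $\Phi$ can be taken within $\Phi$. This needs only countably many internal choices, because for each bound on the number of terms we can select a best approximation on all intervals at once.

Apply Lemma~\ref{lem:restr} to an interval $I$ and to its Cartesian powers. For almost every $(I,Q)$, the map $v\mapsto v(Q\,\cdot)$ preserves the means and Gowers norms of the members of $\Phi$. It also preserves $\|\mathsf Dv-v'\|_2$ for $v,v'$ in their span. It therefore extends to a $*$-homomorphism that is isometric for the $L^2$ and $L^\infty$ norms and commutes with $\mathsf D$. It preserves equivalence and inequivalence, so it commutes with taking components. An element of $\mc A_j$ lies in $\mc A_{j-1}$ exactly when it equals its component in the trivial class, so membership in each $\mc A_j$ is preserved in both directions. Hence the map carries $\mc T_l$ for $w$ onto $\mc T_l$ for $w'$. Thus $\mc B^l(w)$ and $\mc B^l(w')$ match almost surely.

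On each interval, $\mc B^l(w)$ is one of countably many internal partitions built from $\Phi$. Which one occurs is a Borel function of the means, Gowers norms and coefficients used above. So, outside a set of intervals of arbitrarily small measure, $\mc B^l(w)$ is an internal partition of bounded complexity. The same holds for $w'$. Markov's inequality now gives suitable values of $u$ and $n=N-u'$.
\end{proof}

\subsection{Lifting to higher degrees}

\begin{lem}\label{lem:lift}
In Lemma~\ref{lem:match}, let $\e\le10^{-8}$ and let $N$ be large. There are a set $\mc Q\subset\mc P_u$ of density at least $9/10$ and partitions $\mc B_j$ of $\mc M_{n+ju}$ of complexity $\le r$, for all $j\ge2$, with the following property. Let $\mc X_j(Q)$ be the set of $x\in U$ such that $\mc B_j$ and $\mc B_{j+1}$ do not match at $(x,Q)$, and put $\eta_j=\max_{Q\in\mc Q}|\mc X_j(Q)|/|U|$. Then $\sum_{j\ge0}\eta_j\le13\sqrt\e$. In particular $\eta_j=0$ for all large $j$.
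\end{lem}

\begin{proof}
Let $\mc Q$ consist of the $Q$ for which $\mc X_0(Q)$ has density at most $\sqrt\e$. Proportions of primes below refer to $\mc Q$. If $\mc X\subset U$ has density $\beta\le1/100$, then $z\mapsto\E_{Q\in\mc P_u}1_{\mc X}(z/Q)$ has variance $o(\beta)$ by Lemma~\ref{lem:weil}. So the $z$ with $z/Q\in\mc X$ for at least $1/20$ of the $Q$ have density $o(\beta)$.

Suppose that $\mc B_{j+1}$ has been constructed. Call $x$ \emph{bad} if $x\in\mc X_j(Q)$ for more than $1/10$ of the $Q$, and let $\beta_j\le10\eta_j$ be the density of bad points. Assume inductively that $\beta_j,\eta_j\le1/100$. Call $Q$ \emph{irregular} for $z$ if $z/Q'\in\mc X_j(Q)$ for at least $1/20$ of the $Q'$. Call $Q$ \emph{admissible} for $z$ if it is not irregular and $z/Q$ is not bad. Each $Q$ is irregular for a set of $z$ of density $o(\eta_j)$. Hence, outside a set of $z$ of density $o(\eta_j)$, at least $9/10$ of the primes are admissible.

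Fix such a $z$, and let $W_Q$ be the set of multiples of $Q$ in the interval $z$ of $\mc M_{n+(j+2)u}$. Transporting $\mc B_{j+1}$ by $Q$ gives a polynomial $E_Q$ on $W_Q^2$. If $Q$ is admissible, at least $17/20$ of the $Q'$ satisfy both $z/Q\notin\mc X_j(Q')$ and $z/Q'\notin\mc X_j(Q)$. For these, $E_Q$ and $E_{Q'}$ agree on their common domain, since both come from $\mc B_j$.

Two admissible primes share more than $r+1$ such $Q'$. By the uniqueness in Lemma~\ref{lem:glue}, their polynomials agree. Glue $r+1$ of the admissible $E_Q$ to a polynomial $E$. By uniqueness again, $E$ extends all of them. Being the indicator of an equivalence relation with at most $r$ classes is expressed by polynomial identities of bounded degree, the last condition being $\prod_{0\le a<b\le r}(1-E(x_a,x_b))=0$. These hold on powers of every admissible $W_Q$, hence identically. The independence needed in these steps holds because $u=o(H)$.

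This defines $\mc B_{j+2}$ on such intervals, and we leave the other intervals undivided. We obtain
\[
\beta_{j+1}=o(\eta_j),\qquad\eta_{j+1}\le\beta_j+o(\eta_j),
\]
uniformly in $j$. Thus $\eta_1\le11\eta_0$ and $\eta_{j+2}=o(\eta_j+\eta_{j+1})$, which closes the induction and proves the lemma.
\end{proof}

\subsection{Identifying the partitions}

\begin{proof}[Proof of Proposition~\ref{prop:unif}]
Take $\e$ small in terms of $\delta$. Implied constants may now depend on $r$ and $\delta$. Let $\mc R=\Fq[t][Q^{-1}:Q\in\mc Q]$, and let $X$ be the set of monic elements of $\mc R$ of degree $n$. The fibres $X_x$ of $X\to U$ are cosets of $\mc I=\{h\in\mc R:\deg h<n-m\}$.

Put $\alpha,\alpha'\in X_x$ in the same cell if $D\alpha$ and $D\alpha'$ lie in the same cell of $\mc B_j$. Here $j$ is large and $D$ is a product of $j$ primes of $\mc Q$ that clears denominators. By Lemma~\ref{lem:lift} this does not depend on $D$. We get a partition of $X$ that is invariant under all $Q/Q'$ with $Q,Q'\in\mc Q$. On each $X_x$ it has at most $r$ cells and is described by a polynomial $E$ of degree $\le r$ on $X_x^2$. Following the chain $x,xQ,xQ^2,\dots$ for one fixed $Q$, we see that it restricts to $\mc B_0$ on all but a proportion $13\sqrt\e$ of the intervals.

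\emph{Step 1: a finite conductor.} The set $\mc Q$ has density $\gg1/u$ in $\mc M_u$. So it contains a proportion $\gg u^{-2^r}$ of all $r$-dimensional cubes, and hence a cube $(Q_\omega)$ of distinct primes. Choose $a_0$ with $m<p^{a_0}\le pm$. By the Frobenius identity, the elements $\rho_\omega=(Q_\omega/Q_0)^{p^{a_0}}$ form a cube and are trivial in $U$. Apply Lemma~\ref{lem:inv} to each $X_x^2$, with $\mc O=\{h\in\mc R:\deg h\le0\}$. The element $a$ is non-zero, since it has a pole at $Q_\omega$ for $\omega\ne0$. Its numerator and denominator have degree $O(Nu)$. Thus the partition is pulled back under the surjection
\[
X\to\Omega=\Fq[t]/M\times U_{m'}
\]
for some $M$ coprime to all primes in $\mc Q$ and some $m'\ge m$, with $\deg M+m'\ll Nu$.

The ratios $Q/Q'$ generate $\mc G=(\Fq[t]/M)^\times\times U_{m'}$. Otherwise a non-trivial character would be constant on $\mc Q$, contrary to Lemma~\ref{lem:weil}. So the partition of $\Omega$ is invariant under all of $\mc G$.

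\emph{Step 2: a bounded modulus.} Let $b_\omega=\sum_i\omega_it^{i-1}$ and let $D\ne0$ be a polynomial. As a rational function of $y$,
\[
\sum_\omega\frac{(-1)^{|\omega|}}{1+D(y+b_\omega)}
\]
is non-zero and has fewer than $2^r$ zeros. Choose $y\in\mc M_r$ that is not a zero. The value then has a numerator of degree at most $2^r(\deg D+r)$.

At a prime $P\mid M$ we use the cube $1+D(y+b_\omega)$ with $D=1$ if $\deg P>2^rr$, and with $D=P$ otherwise. At infinity we use the same construction in the variable $T$, with $D=T^{m+1}$. By the Chinese remainder theorem these combine to a cube of units in $\Fq[t]/M\times\Fq[T]/T^{m'+1}$, all trivial in $U$. The corresponding $a$ is a unit at the primes of the first kind, has valuation $O(1)$ at the other primes, and has valuation $O(m)$ at infinity. Lemma~\ref{lem:inv} now shows that we may take $\deg M=O(1)$ and $m'=O(N)$.

\emph{Step 3: pretentiousness.} Let $\mc G_1$ be the kernel of $\mc G\to U$. An element of $\mc G_1$ that fixes the cells above one point of $U$ fixes all cells, because $\mc G$ is abelian and transitive on $U$. So the subgroup $\mc G_0$ fixing all cells has index at most $r!$ in $\mc G_1$.

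For $D\mid M$, the classes with $(G,M)=D$ form one $\mc G$-orbit. The map $G\mapsto G/D$ identifies it with $(\Fq[t]/(M/D))^\times\times U_{m'}$. Expand in characters of the image of $\mc G_1$ that are trivial on the image of $\mc G_0$, and extend each of them once to the whole group. On each interval, the indicator of a cell is then a combination, with coefficients in $\mb U$, of $O(1)$ fixed functions $1_{D\mid G}\chi(G/D)$. Here $\chi$ is a Hayes character with bounded modulus and length $O(N)$. By Lemma~\ref{lem:match}(ii), for one such $D$ and $\chi$, the function $g=f\bar\chi$ satisfies
\[
\E_I|\E_{G\in I}g(G)|\gg1,
\]
where $I$ runs over the intervals of $\mc M_{n'}$ and $n'=n-\deg D$.

As in Lemma~\ref{lem:proj}, the logarithmic average of $m_Q$ over $y_0\le\deg Q\le y_1$ is $1+o(1)$ in $L^2$ on every interval. Insert this weight and apply Plancherel's theorem on $U$. For some $y\in[y_0,y_1]$ we get
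\[
\sum_{\xi\in\widehat U}|\E_{Q\in\mc P_y}g\bar\xi(Q)|^2\,|\E_{G\in\mc M_{n'-y}}g\bar\xi(G)|^2\gg1.
\]
The second factors sum to at most $1$. By Lemma~\ref{lem:weil}, distinct $\xi$ have inner product $o(1)$ on $\mc P_y$. So for any fixed $c>0$, the first factor exceeds $c$ for only $O_c(1)$ characters. Hence one of the second factors is $\gg1$. Lemma~\ref{lem:halasz} gives $\mb D(f,\chi\xi e_\theta;n'-y)=O(1)$ for some $\theta$. The distance stays bounded when the cutoff is raised to $CN$, where $C$ is fixed and $CN$ exceeds the length of $\chi\xi$. This contradicts Definition~\ref{def:np}.
\end{proof}

\section{Reduction to Functions of Small Entropy}\label{sec:ent}

Multiplicativity plays no role in this section. Fix $k\ge2$ and distinct $B_1,\dots,B_k\in V_b$. Fix a large $\tau$, put $\theta=\tau^{-2}$, and let $L$ be an integer that is sufficiently large in terms of $\tau$. We let $N\to\infty$ and put $\lambda=\log\log N$. A quantity is \emph{negligible}, written $\negl$, if it is $O_{C,\tau}((\log N)^{-C})$ for every $C$. Terms $o(1)$ may depend on $\tau$, but other implied constants do not unless indicated.

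\subsection{The weights}
Call a prime \emph{small} if its degree lies in $(\lambda^{1.1},(\log N)^{1/4}]$, and let $\mathbf P$ be the product of the small primes. Note that $\deg\mathbf P=N^{o(1)}$. We shall often use the following fact.

\begin{lem}\label{lem:indep}
Let $G$ be uniform modulo $\mathbf P$, and let $h_i$ be $O(1)$ distinct polynomials of degree $(\log N)^{O(1)}$. The sets of small primes dividing the $G+h_i$ are independent, up to a negligible error in total variation.
\end{lem}

\begin{proof}
Different primes behave independently. A prime $P$ contributes an error $O(|P|^{-2})$ unless it divides some $h_i-h_{i'}$, and then it contributes $O(|P|^{-1})$.
\end{proof}

Let $d$ be a power of two in $[\lambda^{1.1},\lambda^{1.2}]$. The number of choices for $d$ tends to infinity. The \emph{window primes} are those with degree in $(d,2d]$, and the \emph{spare primes} are the small primes of degree greater than $\lambda^2$. Let $\mu$ be the probability measure on window primes proportional to $1/|P|$. Let $\Sigma$ be the set of values that the total degree of $L$ independent $\mu$-samples takes with probability at least $d^{-1}L^{-2/3}$. By Chebyshev's inequality, this total degree lies in $\Sigma$ with probability at least $1/2$.

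Call $G$ \emph{good} if exactly $L$ window primes divide it, their total degree lies in $\Sigma$, and at least $\lambda/5$ spare primes divide it. The last condition holds with probability $1-o(1)$, so $G$ is good with probability $\gg_L1$. Let $\kappa=\kappa_d$ be the indicator of the good polynomials, normalized to have mean one. Different windows are disjoint, so $\E\kappa_d\kappa_{d'}=1+o(1)$ for $d\ne d'$. With Lemma~\ref{lem:indep} this gives
\begin{equation}\label{eq:kappa}
\E_{G\in\mc M_N}\Big|\E_d\prod_i\kappa(G+B_i)-1\Big|^2=o(1).
\end{equation}

The following dense model argument, in the spirit of~\cite{gt}, will remove the weights at the end.

\begin{lem}\label{lem:dense}
Let $\log N\le u\le(\log N)^2$ and $a_i\colon\mc M_{N+u}\to\mb U$, where $a_2,\dots,a_k$ may depend on $d$ but $a_1$ does not. There are $a_i'\colon\mc M_{N+u}\to\mb U$, with $a_1'=a_1$, such that, uniformly in these data,
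\[
\E_d\E_{Q\in\mc P_u}\Big|\E_G\prod_i(\kappa a_i)(G+QB_i)-\E_G\prod_ia_i'(G+QB_i)\Big|=o(1).
\]
\end{lem}

\begin{proof}
Pass to the limit with $d$ as a parameter. Let $\Pi$ be the conditional expectation onto the local phases of degree $<k$ on intervals of dimension $u$. By Lemma~\ref{lem:indep}, the functions $\kappa_d-1$, and $(\kappa_d-1)(\kappa_{d'}-1)$ for $d\ne d'$, have $U^k(N+u,u)$ norm $o(1)$. The first fact gives $\Pi\kappa=1$, so $a_i'=\Pi(\kappa a_i)$ is $1$-bounded for $i\ge2$. The second gives $\|\E_d(\kappa_d-1)v_d\|_2=0$ for all local phases $v_d$, so $\Pi((\kappa-1)a_1)=0$. By Lemma~\ref{lem:tz}(i), each $\kappa a_i-a_i'$ has norm zero for almost all $d$. Now apply Lemma~\ref{lem:vn} to one factor at a time.
\end{proof}

Put $K=\lceil\tau(\log N)/d\rceil$ and $K'=\lceil(\log N)^{1/4}\rceil$. Consider the squarefree products of $K$ window primes and of $K'$ spare primes of each possible degree. Their spare part has degree $O((\log N)^{3/4})$. Let $\mc D$ be the set of those of degree $\ell$, where $\ell$ is chosen to maximize $q^{-\ell}|\mc D|$. Then $\ell\asymp\tau\log N$. Also $|\mc D|=q^\ell N^{-o(1)}$, because the sum of $1/|P|$ over window primes tends to $\log2$ and $2^KK!=N^{o(1)}$. Put
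\[
\nu(G)=\E_{D\in\mc D}m_D(G)\kappa(G/D).
\]
This density has period $\mathbf P^2$ and is unchanged when $G$ is multiplied by a prime that is not small. At most $2^{K+L}q^{O((\log N)^{3/4})}$ values of $D$ contribute, so $\nu\le N^{o(1)}$.

Put $H=\ell+b$. Intervals in $\mc M_{N+\ell+\sigma}$ will now have dimension $H+\sigma$. We write them as $G_0+V_{H+\sigma}$, with the \emph{base point} $G_0$ divisible by $t^{H+\sigma}$. The \emph{entropy} of a function $v$ is the logarithm of the number of distinct functions $h\mapsto v(G_0+h)$. For $c\colon\mc D\to\mb U$ put
\[
\Lambda(a_1,\dots,a_k)=\E_{D\in\mc D}\,c(D)\,\E_{G\in\mc M_N}\prod_i\kappa(G+B_i)a_i(D(G+B_i)).
\]

\begin{prop}[Correlations are controlled by functions of small entropy]\label{prop:ent}
Let $N$ be large in terms of $\tau$, and let $a_1,\dots,a_k\colon\mc M_{N+\ell}\to\mb U$. For each $i$ there is $v\colon\mc M_{N+\ell}\to\mb U$ of entropy at most $N^{O(1/\tau)}$ such that
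\[
|\Lambda(a_1,\dots,a_k)|\le|\E\,\nu a_i\bar v|+O(\theta).
\]
\end{prop}

\subsection{The distribution of prime factors}
Choose $D\in\mc D$ and $G\in\mc M_N$ uniformly, and list the window primes of $D$ in a random order $P_1,\dots,P_K$. Let $\mb P_i$ be this measure weighted by $\kappa(G+B_i)$. Let $\mb P$ be the measure weighted by $\prod_i\kappa(G+B_i)$; its normalizing constant is $1+\negl$. Unmarked expectations refer to $\mb P$.

Write $D(G+B_i)=G_0+h_i$, where the base point $G_0$ does not depend on $i$. Put $Y=G_0\bmod\mathbf P^2$. The weights are determined by $Y$, $D$ and the $h_i$. Hence, given these data, $G_0$ is uniform among the base points in the class $Y$.

Let $\mc E_i$ be the set of the $L$ window primes dividing $G+B_i$. Put
\[
\Theta_{i,j}=(Y,h_i,P_1,\dots,P_j),\qquad\mc R_{i,j}=\mc E_i\cup\{P_{j+1},\dots,P_K\}.
\]
Then $\Theta_{i,j}$ determines $\mc R_{i,j}$, which is the set of window primes dividing $(G_0+h_i)/(P_1\cdots P_j)$. Finally choose $R_i\in\mc E_i$ uniformly and independently, and put $\mathbf R_{-i}=(R_{i'})_{i'\ne i}$.

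\begin{lem}\label{lem:model}
Let $0\le j\le(1-\theta)K$.
\begin{enumerate}
\item[(i)] The laws of $\Theta_{i,K}$ under $\mb P$ and $\mb P_i$ differ negligibly. In particular $G_0+h_i$ has density $\nu$, up to a negligible error in total variation.
\item[(ii)] Let $0\le\Psi\le1$. If $\int\Psi(\Theta,\cdot)\,d\mu^{\otimes(k-1)}$ is negligible uniformly in $\Theta$, then $\E\Psi(\Theta_{i,K},\mathbf R_{-i})$ is negligible.
\item[(iii)] Let $y(R)$, $R\in\mc R_{i,j}$, be vectors of norm at most $\beta\le1$ in a Hilbert space, where $y$ and $\beta$ are determined by $\Theta_{i,j}$. Then
\[
\E\big\|\E_{R\in\mc E_i}y(R)-\E_{R\in\mc R_{i,j}}y(R)\big\|^2\ll L^{-1/3}\E\beta^2+\negl.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Work under $\mb P_i$. Put $Z=G_0+h_i$, and let $Z_0$ be the part of $Z$ composed of small primes. Outside a negligible event, $Z_0$ is squarefree and has degree at most $(\log N)^2$. Condition on $Z_0$ and $P_1,\dots,P_K$. Then $Z/Z_0$ is a uniform unit modulo $\mathbf P$. Even given $Z$, the polynomial $D$ is uniform among the divisors of $Z_0$ in $\mc D$ with the prescribed window part. There are at least $\lambda/5$ surplus spare primes, each exchangeable with $K'$ others. So there are at least $\exp(c\lambda^2)$ such divisors, for some $c>0$. Let $D,D'$ be two independent choices.

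(i) Suppose $D\ne D'$. A small prime $P\nmid Z_0$ divides $Z/D+B_{i'}-B_i$ exactly when $Z\equiv D(B_i-B_{i'})\bmod P$, and similarly for $D'$. The $2k-2$ polynomials $D(B_i-B_{i'})$ and $D'(B_i-B_{i'})$ are distinct and prime to $P$. The proof of Lemma~\ref{lem:indep} therefore shows that the corresponding $2k-2$ values of $\kappa$ are independent with mean one, up to negligible errors. Hence the conditional expectation of $\prod_{i'\ne i}\kappa(G+B_{i'})$ given $\Theta_{i,K}$ is $1+\negl$ in mean square. This proves (i).

(ii) Let $\rho(\mathbf R)$ be the probability, given $\Theta_{i,K}$, that $R_{i'}\mid G+B_{i'}$ for all $i'\ne i$. At negligible cost we restrict to tuples of distinct window primes not dividing $Z_0$. Since $\mb P\ll_L\mb P_i$, by Cauchy--Schwarz it is enough to prove
\[
\E_{\mb P_i}\sum_{\mathbf R}\frac{\rho(\mathbf R)^2}{\mu^{\otimes(k-1)}(\mathbf R)}\le(\log N)^{O(1)}.
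\]
Expand the square using $D$ and $D'$. For each tuple, the divisibility conditions have probability $O(\mu^{\otimes(k-1)}(\mathbf R))$ over $Z$, so the tuple contributes $O(1)$. If $D\ne D'$, each of its entries must divide $D-D'$, which leaves $(\log N)^{O(1)}$ tuples. The case $D=D'$ contributes $\exp(-c\lambda^2)q^{O(d)}=o(1)$.

(iii) By (i) we may work under $\mb P_i$. Given $\Theta_{i,j}$, the set $\mc E_i$ is uniform among the $L$-element subsets of $\mc R_{i,j}$ with a prescribed total degree in $\Sigma$. The primes $P_1,\dots,P_K$ are independent $\mu$-samples conditioned on an event of probability at least $(\log N)^{-2}$. By Chernoff's bound, outside a negligible event, every degree occurs in $\mc R_{i,j}$ with $1+o(1)$ times its $\mu$-frequency.

Thus a random ordering of $\mc E_i$ is obtained from $L$ independent uniform samples of $\mc R_{i,j}$ by conditioning on an event of probability $\gg d^{-1}L^{-2/3}$. Given any $L-1$ of the samples, this event has probability $O(1/d)$. So those $L-1$ samples have density $O(L^{2/3})$ relative to independent ones. The average of $y$ over them therefore has mean square deviation $O(L^{2/3}\beta^2/L)$. Averaging over the omitted sample gives (iii).
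\end{proof}

\subsection{The martingale argument}

\begin{proof}[Proof of Proposition~\ref{prop:ent}]
By rounding, we may assume that the $a_i$ take $N^{O(1)}$ values. Given $Y$, we regard the values $a_i(G_0+h)$ as random variables depending on $G_0$. Conditional expectations and the norm $\|\cdot\|$ refer to this $L^2$ space.

Let $\mc Z$ be a set of window primes and let $\alpha\ge0$ be an integer. Call $h\in V_H$ \emph{revealed} if $G_0+h$ is divisible by an element of $\mc D$ having at most $\alpha$ window primes outside $\mc Z$. This depends on $G_0$ only through $Y$. Let $\mc F(\mc Z,\alpha)$ be the $\sigma$-algebra generated by all $a_i(G_0+h)$ with $h$ revealed.

Choose $\mc Z$ at random, independently of everything else. It consists of independent $\mu$-samples, whose number is uniform in $[1,\exp(\lambda^{1.05})]$. Adding $O(1)$ further samples changes its law negligibly. Put $\mc Z_j=\mc Z\cup\{P_1,\dots,P_j\}$ and
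\[
\Lambda_{j,\alpha}=\E\,c(D)\prod_i\E\big(a_i(G_0+h_i)\mid\mc F(\mc Z_j,\alpha)\big).
\]

Fix $j<(1-\theta)K$ and $\alpha$. Write $\Pi$, $\Pi^+$ and $\Pi_{\mathbf R}$ for the conditional expectations onto $\mc F(\mc Z_j,\alpha)$, $\mc F(\mc Z_j,\alpha+1)$ and $\mc F(\mc Z_j\cup\mathbf R,\alpha)$. Abbreviate $a_i(G_0+h_i)$ to $a_i$, and put $x_i=\Pi^+a_i-\Pi a_i$. We shall prove
\begin{equation}\label{eq:step}
|\Lambda_{j+1,\alpha}-\Lambda_{j,\alpha}|\le\theta^2\sum_i\E\|x_i\|^2+\negl.
\end{equation}

\emph{Step 1: deduction from~\eqref{eq:step}.} As $\alpha$ varies, the $x_i$ are martingale differences, so $\sum_\alpha\|x_i\|^2\le1$. If $\alpha\ge\theta K$ and $j=\lceil(1-\theta)K\rceil$, then all $h_i$ are revealed and $\Lambda_{j,\alpha}=\Lambda+\negl$. Sum~\eqref{eq:step} over $j$ and average over $\theta K\le\alpha\le2\theta K$. We get
\[
\Lambda=\E_\alpha\Lambda_{0,\alpha}+O(\theta).
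\]
By Lemma~\ref{lem:model}(i), for some fixed $\mc Z$ and $\alpha\le2\theta K$ we have $|\Lambda|\le\E\,\nu|w|+O(\theta)$, where
\[
w(G_0+h)=\E\big(a_i(G_0+h)\mid\mc F(\mc Z,\alpha)\big).
\]
Take $v=w/|w|$, with $v=0$ where $w=0$. Then $\E\,\nu a_i\bar v=\E\,\nu|w|$. On an interval, $v$ is determined by $Y$ and the revealed values. Each element of $\mc D$ has $q^b$ multiples in the interval, so the number of revealed points is at most
\[
q^{O((\log N)^{3/4})}(|\mc Z|+1)^Kq^{O(\theta Kd)}=N^{O(1/\tau)}.
\]
This gives the entropy bound.

\emph{Step 2: moving to the primes in $\mc E_i$.} Put $P=P_{j+1}$. Adjoining one prime reveals no more than raising $\alpha$ by one, so $\Pi_Pa_i=\Pi a_i+\Pi_Px_i$. Therefore
\[
\Lambda_{j+1,\alpha}-\Lambda_{j,\alpha}=\sum_{\emptyset\ne I\subset\{1,\dots,k\}}\E\,W_I\prod_{i\in I}\Pi_Px_i,\qquad W_I=c(D)\prod_{i\notin I}\Pi a_i.
\]
The terms with $|I|=1$ vanish because $\Pi x_i=0$. Fix $I$ with $|I|\ge2$.

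Choose integers $J_1,\dots,J_k$, each large in terms of $\theta$ and the previous ones, and take $L$ large in terms of all of them. The operator $\mathsf N_i=\E_{R\in\mc R_{i,j}}\Pi_R$ satisfies $0\le\mathsf N_i\le1$. Put
\[
y_i=\sum_{0\le l<J_i}(1-\mathsf N_i)^lx_i,\qquad z_i=\E_{R\in\mc E_i}\Pi_Ry_i.
\]
Then $y_i$ is determined by $\Theta_{i,j}$ and $\mc Z$, and
\[
\Pi y_i=0,\qquad\|y_i\|\le J_i\|x_i\|,\qquad|y_i|\le2^{J_i+1},\qquad x_i-\mathsf N_iy_i=(1-\mathsf N_i)^{J_i}x_i.
\]
Given everything but the order of $P_{j+1},\dots,P_K$, the prime $P$ is uniform on a set containing at least half of $\mc R_{i,j}$. Hence
\[
\E\|\Pi_P(x_i-\mathsf N_iy_i)\|^2\le2\,\E\la\mathsf N_i(1-\mathsf N_i)^{2J_i}x_i,x_i\ra\le J_i^{-1}\E\|x_i\|^2.
\]
Combining this with Lemma~\ref{lem:model}(iii) gives
\[
\E\|\Pi_P(x_i-z_i)\|^2\ll(J_i^{-1}+J_i^2L^{-1/3})\E\|x_i\|^2+\negl.
\]
Replace $x_i$ by $z_i$ for $i\in I$, in increasing order. At each replacement, bound the difference and one other factor indexed by $I$ in $L^2$, and bound the rest in $L^\infty$. The factors already replaced cost a constant depending only on the earlier $J_{i'}$. By the choice of parameters, the total error is acceptable for~\eqref{eq:step}. Writing $Z_i=\Pi_{R_i}y_i$, it remains to show that
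\begin{equation}\label{eq:vanish}
\E\,W_I\prod_{i\in I}\Pi_PZ_i=\negl.
\end{equation}

\emph{Step 3: stability.} Write $\approx$ for a difference that is negligible in mean square. We claim that
\begin{equation}\label{eq:stable}
\Pi_{P,\mathbf R_{-i}}Z_i\approx\Pi_PZ_i,\qquad\Pi_{\mathbf R_{-i}}Z_i\approx\Pi Z_i=0.
\end{equation}
By Lemma~\ref{lem:model}(ii), we may fix $\Theta_{i,K}$ and $R_i$, and replace $\mathbf R_{-i}$ by independent $\mu$-samples. Let $\mc Z'$ be $\mc Z$ with these samples added.

Suppose that $W(\mc Z)$ is a bounded family of random variables with $W(\mc Z')\approx W(\mc Z)$, and that $\mc G(\mc Z)$ is a $\sigma$-algebra increasing with $\mc Z$. Consider
\[
\E(W(\mc Z)\mid\mc G(\mc Z')),\qquad\E(W(\mc Z')\mid\mc G(\mc Z')),\qquad\E(W(\mc Z)\mid\mc G(\mc Z)).
\]
The first two are $\approx$ by assumption. The last two have the same mean square up to a negligible error, since $\mc Z$ and $\mc Z'$ have nearly the same law. The third is a projection of the first. By Pythagoras, all three are $\approx$.

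In particular, the property $W(\mc Z')\approx W(\mc Z)$ is preserved by each of our conditional expectations, uniformly. It is also preserved by averages. It holds trivially for $a_i$, and $Z_i$ is obtained from $a_i$ by $O_\tau(1)$ such operations. So it holds for $Z_i$, and one more application gives~\eqref{eq:stable}.

Now replace $\Pi_PZ_i$ by $Z_i$ in~\eqref{eq:vanish}, one factor at a time. At each step all the other factors are measurable with respect to $\mc F(\mc Z_j\cup\{P\}\cup\mathbf R_{-i},\alpha)$. So the error is negligible by the first part of~\eqref{eq:stable}. Finally, fix $i\in I$. In $\E\,W_I\prod_{i'\in I}Z_{i'}$ we may replace $Z_i$ by $\Pi_{\mathbf R_{-i}}Z_i\approx0$. This proves~\eqref{eq:vanish}.
\end{proof}

\section{Elliott's Conjecture}\label{sec:ell}

The following proposition takes the place of the entropy decrement argument.

\begin{prop}\label{prop:dec}
Let $k\ge2$, let $B_1,\dots,B_k$ be distinct, and let $A\in\mc M$. Let $g_i\colon\mc M\to\mb U$ satisfy $g_i(DG)=\gamma_i(D)g_i(G)$ whenever $(D,A)=1$, where $\gamma_i$ is completely multiplicative and unimodular. Suppose that $\|g_1\|_{U^k(N,H)}=o(1)$ whenever $H\le N$ and $H/\log N\to\infty$. Then
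\[
\E_{G\in\mc M_N}\prod_ig_i(G+B_i)=o(1).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:dec}]
We use the reductions of~\cite[Section 2]{tao}. Write $f_i=\tilde f_i*h$, where $\tilde f_i$ is completely multiplicative and agrees with $f_i$ on primes. Then $h(P)=0$ and $|h(P^j)|\le2$, so $\sum_E|h(E)|/|E|<\infty$. At an arbitrarily small cost we may keep only finitely many divisors $E$. For each of them, split $G$ into classes $G=EG'+R$ with $E\mid A_iR+B_i$. The resulting forms in $G'$ again have monic leading coefficients and are pairwise non-proportional. Treating one index at a time, we may assume that all $f_i$ are completely multiplicative.

If $\sum_P(1-|f_1(P)|)/|P|=\infty$, then $|f_1|$ has mean $o(1)$ by Lemma~\ref{lem:halasz}, and we are done. Otherwise, choose independent unimodular values $\mathbf f_i(P)$ with $\E\,\mathbf f_i(P)^j=f_i(P)^j$ for all $j\ge0$, using harmonic measure on the circle. Extend them completely multiplicatively. The correlation of the $f_i$ is the expected correlation of the $\mathbf f_i$. Also $\E\,\mb D(\mathbf f_1,f_1;\infty)^2<\infty$, so $\mathbf f_1$ is almost surely non-pretentious by the triangle inequality for $\mb D$. By dominated convergence we may assume that all $f_i$ are unimodular.

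Put $A=\prod_iA_i$ and multiply the $i$th argument by $A/A_i$. Up to a constant factor, the correlation becomes
\[
\E_{G\in\mc M_{N+\deg A}}1_{A\mid G}\prod_if_i(G+B_iA/A_i),
\]
and the shifts are distinct. Add constant functions if necessary, so that $k\ge2$ and one shift is zero. Absorb $1_{A\mid G}$ into the function with shift zero. Since $1_{A\mid G}$ is an average of linear phases, this does not increase Gowers norms. Propositions~\ref{prop:unif} and~\ref{prop:dec} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gowers}]
For fixed $H_0$ and large $N$ we have $\|f\|_{U^k(N,H)}\le\|f\|_{U^k(N,H_0)}$. Theorem~\ref{thm:main} applies to every $h\in V_{H_0}^k$ for which the $\omega\cdot h$ are distinct. The other $h$ form a proportion $O(q^{-H_0})$. Let $H_0\to\infty$.
\end{proof}

\subsection{Removing a divisibility condition}
We turn to Proposition~\ref{prop:dec}. Let $\tau\to\infty$ with $N$, so slowly that all the $o(1)$ and $N^{o(1)}$ estimates of Section~\ref{sec:ent} remain valid. We use Subsection~\ref{sec:limit} with $n=N+\ell$, with the density $\nu$ of Section~\ref{sec:ent}, with $d$ as a further parameter, and with
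\[
y_0=\tau^{1/8}\log N,\qquad y_1=\tau^{1/4}\log N,\qquad y_2=\tau^{1/2}\log N.
\]
Thus $y_2=o(H)$, where $H=\ell+b$. Our class consists of the \emph{simple} functions, by which we mean bounded internal functions of entropy $N^{o(1)}$. They form an algebra that is closed under composition with bounded maps. Each $S_Q$ preserves them, since specifying the position of the multiples of $Q$ in an interval takes only $(\log N)^{O(1)}$ bits.

\begin{lem}\label{lem:info}
Let $y_0\le y\le y_2$. Let $X$ be a function of the base point $G_0$ that takes $\exp(N^{o(1)})$ values, and let $|Z_Q|\le N^{o(1)}$. Then
\[
\E_{Q\in\mc P_y}\E_{G_0}Z_Q(X,G_0\bmod Q)=\E_{Q\in\mc P_y}\E_{G_0}\E_{\rho\bmod Q}Z_Q(X,\rho)+o(1).
\]
\end{lem}

\begin{proof}
The residues of $G_0$ modulo any $\lceil N^{1/2}\rceil$ primes of degree $y$ are independent and uniform. The sum of their mutual informations with $X$ is therefore at most the Shannon entropy of $X$. So the mutual information between $X$ and $G_0\bmod Q$ is at most $N^{-1/2+o(1)}$ on average over $Q$. Apply Pinsker's inequality.
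\end{proof}

Since $\nu\le N^{o(1)}$ and $\nu$ has entropy $N^{o(1)}$, this gives $\E_Q\E\,\nu m_Qv=\E\,\nu v+o(1)$ for simple $v$. So~\eqref{eq:iso} holds and Lemma~\ref{lem:proj} applies. Part (ii) of that lemma concerns a typical pair of levels, whereas we need the levels $u$ and $0$. The next lemma lets us pass from one to the other.

\begin{lem}\label{lem:comm}
As maps $\mc H_{u-u'}\to\mc H_0$, we have $S_uS_{u'}^*=S_{u'}^*S_u$.
\end{lem}

\begin{proof}
Let $v$ and $v'$ be $1$-bounded simple functions at the levels $u-u'$ and $0$. Choose a simple $w$ at level $u$ with $\|w-S_{u'}^*v\|\le\e$. For $P\in\mc P_{u'}$ and $Q\in\mc P_u$ put
\[
b_P=m_P\cdot\big(\gamma(P)v(\cdot/P)-w\big),\qquad v'_Q=\gamma(Q)v'(\cdot/Q).
\]
By~\eqref{eq:iso}, every $1$-bounded simple $\phi$ satisfies
\begin{equation}\label{eq:orth}
|\E_P\la b_P,\phi\ra|=|\la S_{u'}^*v-w,\phi\ra|\le\e,
\end{equation}
and
\begin{equation}\label{eq:defect}
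\la S_uv,S_{u'}v'\ra-\la S_uw,v'\ra=\E_Q\E_{P\ne Q}\la b_P,m_Qv'_Q\ra.
\end{equation}
It is enough to bound~\eqref{eq:defect} by $\e$.

For a residue $\rho$ modulo $Q$, put $W_\rho=\{h\in V_{H+u}:Q\mid\rho+h\}$. Let $\mc V_{Q,\rho}$ be the set of functions $h\mapsto v'_Q(G_0+h)$ on $W_\rho$ that arise from base points $G_0\equiv\rho$. It has $\exp(N^{o(1)})$ elements. For $\psi\in\mc V_{Q,\rho}$ and an arbitrary base point $G_0$, put
\[
\beta_P(\psi)=1_{P\ne Q}\E_{h\in W_\rho}(\nu b_P)(G_0+h)\bar{\psi(h)}.
\]
This is bounded by $N^{o(1)}$. By Hoeffding's inequality and a union bound, there is a sample $\mc P'$ of $N^{o(1)}$ primes from $\mc P_{u'}$ with
\[
\max_\psi|\E_{P\in\mc P'}\beta_P(\psi)-\E_{P\in\mc P_{u'}}\beta_P(\psi)|=o(1)
\]
on average over $Q$ and $G_0$. We can arrange this both for $\rho\equiv G_0$ and for uniform $\rho$.

Put $Z_Q=\max_\psi|\E_{P\in\mc P'}\beta_P(\psi)|$. Its average with $\rho\equiv G_0$ bounds~\eqref{eq:defect}. For given $\rho$, it depends on $G_0$ only through the restrictions $X$ of the functions $\nu b_P$, $P\in\mc P'$, to the interval. By Lemma~\ref{lem:info} we may therefore take $\rho$ uniform.

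For each $\rho$, choose a maximizing $\psi$ and rotate it so that the average defining $Z_Q$ is non-negative. The sets $W_\rho$ partition $V_{H+u}$, so these choices form a $1$-bounded function $\phi_Q$. On each interval it is determined by $X$, so it is simple. The average of $Z_Q$ is then $\E_Q\E_{P\in\mc P_{u'}}\la b_P,\phi_Q\ra+o(1)$, and~\eqref{eq:orth} applies.
\end{proof}

\begin{cor}\label{cor:lift}
For almost all $d$, $u$ and $Q\in\mc P_u$ we have $S_QF_u=F_0$.
\end{cor}

\begin{proof}
The operators $S_u$ and $S_{u'}$ commute, and hence so do their adjoints. Lemmas~\ref{lem:proj} and~\ref{lem:comm} give
\begin{align*}
S_uF_u&=\E_{u'}S_{u'}^*S_uF_{u-u'}=\E_{u'}S_{u'}^*F_{-u'}=F_0,\\
S_u^*F_0&=\E_{u'}S_{u'}^*S_u^*F_{-u'}=\E_{u'}S_{u'}^*F_{u-u'}=F_u.
\end{align*}
Hence $\|F_u\|=\|F_0\|$, and $\E_Q\|S_QF_u-F_0\|^2=0$ by~\eqref{eq:iso}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
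Let $C$ be the limit of the correlation along an arbitrary non-principal ultrafilter. We must show that $C=0$. Put $c=\bar{\gamma_1\cdots\gamma_k}$. By~\eqref{eq:kappa},
\[
C=\E_d\Lambda(g_1,\dots,g_k).
\]

Let $\e>0$. The projection of $g_i$ onto $\mc H_u$ is a conditional expectation. So it lies within $\e$ in $L^2$ of a $1$-bounded simple function $w_i$. By Corollary~\ref{cor:lift} with $g=g_i$, the function $g_i-\bar{\gamma_i(Q)}w_i(Q\,\cdot)$ at level zero has inner product at most $\e$ with every $1$-bounded simple function. Here $d$, $u$ and $Q$ are parameters. Apply Proposition~\ref{prop:ent} to one factor at a time, and substitute $G$ for $QG$. This gives
\[
C=\E_{d,u}\E_{Q\in\mc P_u}\E_{D\in\mc D}\,c(QD)\,\E_{G\in\mc M_{N+u}}m_Q(G)\prod_i\kappa(G+QB_i)w_i(D(G+QB_i))+O(\e).
\]

The points $DG$ and $D(G+QB_i)$ lie in one interval at level $u$. Write $DG=G_0+h$, and let $X$ record $G_0\bmod\mathbf P^2$ and the restrictions of the $w_i$ to the interval. The average over $D$ and $h$ is a function of $X$ and $G_0\bmod Q$, bounded by $N^{o(1)}$. By Lemma~\ref{lem:info} we may delete the factor $m_Q(G)$.

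The resulting average equals $\E_{d,u}\E\,\nu w_1\phi$, where
\[
(\nu\phi)(Z)=\E_Dm_D(Z)\kappa(Z/D)\,\E_Qc(QD)\prod_{i\ge2}\kappa\big(Z/D+Q(B_i-B_1)\big)w_i\big(Z+QD(B_i-B_1)\big).
\]
The function $\phi$ has entropy $N^{o(1)}$. By Lemma~\ref{lem:indep}, the average over $Q$ of the product of the weights $\kappa$ with $i\ge2$ is $1+o(1)$ in mean square. So $\phi$ is within $o(1)$ in $L^1(\nu)$ of a $1$-bounded simple function. We may therefore replace $w_1$ by $g_1$ at a cost of $O(\e)$.

For each $d$ and $u$, choose the $D$ that makes the largest contribution. Put $a_1=g_1$, and put $a_i=w_i(D\,\cdot)$ for $i\ge2$. Then
\[
|C|\le\E_{u,d}\E_{Q\in\mc P_u}\Big|\E_{G\in\mc M_{N+u}}\prod_i(\kappa a_i)(G+QB_i)\Big|+O(\e).
\]
Lemma~\ref{lem:dense} removes the weights $\kappa$. Since $y_0/\log N\to\infty$, the hypothesis gives $\|g_1\|_{U^k(N+u,u)}=o(1)$ uniformly in $u$. Lemma~\ref{lem:vn} now yields $C=O(\e)$. As $\e$ was arbitrary, $C=0$.
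\end{proof}

\end{document}
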